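\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{ex}[defin]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem*{theorem-no}{Theorem}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\tr}{tr}

\title{A linear gap for the critical exponent of Kleinian groups of small cohomological dimension}
\author{Claude}
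\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\footnotesize
We prove that a discrete, torsion-free group of isometries of $\HH^n$ of cohomological dimension $k$, with $n\geq 2k+2$, has critical exponent at most $(1-\kappa_k)(n-1)$, where $\kappa_k>0$ depends only on $k$. The case $k=1$ solves the gap problem for Schottky groups in all dimensions $n\geq 4$, with a gap of the optimal order in $n$. The analogous bound holds in complex and quaternionic hyperbolic spaces.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $\Gamma$ be a discrete group of isometries of a proper metric space $X$ and let $o\in X$. The exponential growth rate of the orbit,
$$h_\Gamma:=\limsup_{T\to+\infty}\frac1T\log\#\big(\Gamma o\cap\overline B(o,T)\big),$$
is called the \emph{critical exponent} of $\Gamma$. In this paper $X$ is the real, complex or quaternionic hyperbolic space $\HH^n_\KK$, normalized so that its largest sectional curvature is $-1$. In the real case we write $\HH^n$. The volume entropy $h_X$ equals $n-1$, $2n$ and $4n+2$ respectively. We always have $h_\Gamma\leq h_X$, with equality for lattices. \vspace{2mm}

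\noindent Cavallucci \cite{Cav21} considered non-elementary, torsion-free, quasiconvex-cocompact groups of codiameter at most $D$ acting on $\delta$-hyperbolic spaces. He proved that this class is closed under equivariant Gromov-Hausdorff limits, that the critical exponent is continuous on it, and that the isomorphism type is eventually constant along converging sequences. It follows by compactness that Schottky groups of $\HH^n$, $n\geq 3$, of codiameter at most $D$ satisfy $h_\Gamma\leq n-1-\varepsilon(n,D)$. Indeed a limit with exponent $n-1$ would be both a free group and a cocompact lattice.

We are interested in what is left of this gap when neither $D$ nor $n$ is bounded. In $\HH^2$ and $\HH^3$ there are discrete free groups with $h_\Gamma=n-1$. The \emph{gap problem} (see \cite{Kap08}) asks whether for $n\geq4$ the exponents of all Schottky groups stay away from $n-1$. We prove that they stay below a fixed fraction of $n-1$. We denote by $\cd_\QQ$ the rational cohomological dimension and by $\lambda_0$ the bottom of the $L^2$-spectrum of the Laplacian.

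\begin{theorem}\label{theo-main}
For every $k\geq1$ there is $\kappa_k\in(0,\frac12]$ with the following property. Let $X=\HH^n_\KK$ with $n\geq 2k+2$, and let $\Gamma<\Isom(X)$ be discrete and torsion-free with $\cd_\QQ\Gamma\leq k$. Then
\begin{itemize}
\item[(i)] $h_\Gamma\leq(1-\kappa_k)\,h_X$, and
\item[(ii)] $\lambda_0(\Gamma\backslash X)\geq\kappa_k(1-\kappa_k)\,h_X^2$.
\end{itemize}
\end{theorem}

The group is not assumed to be convex cocompact, or even finitely generated. For $k=1$ the theorem applies to all discrete free groups as soon as $n\geq4$. We deduce the same bound for surface groups and hyperbolic $3$-manifold groups (Corollary \ref{cor-amenable}). We also deduce that a limit set of small topological dimension cannot have almost full Hausdorff dimension (Corollary \ref{cor-limit-set}). Every $\HH^n$ carries Schottky groups with $h_\Gamma>\frac{n-1}2$ (Example \ref{ex-half}), so the gap has exactly the order of $n$. We do not determine the best value of $\kappa_k$.

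The proof has two ingredients. The first one turns the bound on the dimension of $\Gamma$ into a spectral gap for an auxiliary group $\Pi$. By a \emph{coupling} of two countable groups $\Gamma$ and $\Pi$ we mean a standard $\sigma$-finite measure space $(\Omega,\nu)$ with commuting, measure-preserving actions of $\Gamma$ on the left and of $\Pi$ on the right, each of which is free and has a Borel fundamental domain. Both domains may have infinite measure.

\begin{theorem}\label{theo-coupling}
Let $k\geq1$ and let $\Pi$ be the fundamental group of a finite aspherical simplicial complex, with $\ell^2$-Betti number $b^{(2)}_{k+1}(\Pi)>0$. There are $s_1,\ldots,s_N\in\Pi$ and $\rho\in(0,1)$ such that, for every countable group $\Gamma$ with $\cd_\QQ\Gamma\leq k$ and every coupling $\Omega$ of $\Gamma$ and $\Pi$, the operator
$$P\psi(z)=\frac1N\sum_{i=1}^N\psi(zs_i)$$
has norm at most $\rho$ on $L^2(\Gamma\backslash\Omega)$.
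\end{theorem}

We take for $\Pi$ a cocompact lattice of $\HH^{2k+2}$. It is a discrete subgroup of $\Isom(X)$, so $\Isom(X)$ is a coupling of $\Gamma$ and $\Pi$. This choice already gives $h_\Gamma\leq h_X-\varepsilon_k$, with $\varepsilon_k$ independent of $n$. To gain a factor $n$ we need $\Pi$ to move through $X$ at speed $O(1/n)$ while still going to infinity. The second ingredient achieves this by replacing the inclusion $\HH^{2k+2}\subseteq X$ with a random map.

\begin{theorem}\label{theo-folding}
Let $2\leq m\leq n$ and let $o\in\HH^m\subseteq\HH^n$. There is a random $1$-Lipschitz map $F\colon\HH^m\to\HH^n$ with $F(o)=o$ such that:
\begin{itemize}
\item[(i)] for all $x_1,\ldots,x_p\in\HH^m$, the law of $(F(gx_1),\ldots,F(gx_p))$ modulo $\Isom(\HH^n)$ does not depend on $g\in\Isom(\HH^m)$;
\item[(ii)] $F$ is almost surely proper;
\item[(iii)] $\EE\,d(F(x),F(y))\leq\frac{8m}{n-1}\,d(x,y)+2$ for all $x,y\in\HH^m$.
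\end{itemize}
\end{theorem}

The map is obtained by folding $\HH^n$ along a Poisson sequence of hyperplanes. The difficulty is that (ii) and (iii) compete with each other: we have to stop folding before properness is lost.\vspace{2mm}

\noindent For \emph{classical} Schottky groups, whose generators pair round spheres, a gap was proved by Phillips and Sarnak \cite{PS85} for $n\geq4$ and by Doyle \cite{Doy88} for $n=3$. For general free groups the best previous result that we know is the following.

\begin{theorem-no}[Bowen, \cite{Bow15}]
For every even $n\geq4$ there is $\varepsilon_n>0$ such that $\lambda_0(\Gamma\backslash\HH^n)\geq\varepsilon_n$ for every discrete free group $\Gamma<\Isom(\HH^n)$.
\end{theorem-no}

\noindent The idea of obtaining a gap from $\ell^2$-Betti numbers is Bowen's. His theorem compares with Theorem \ref{theo-main} as follows.
\begin{itemize}
\item[-] He uses the $\ell^2$-Betti numbers of a lattice of the ambient space, which all vanish when $n$ is odd. In Theorem \ref{theo-coupling} the group $\Pi$ need not be a lattice of $X$, and the parity of $n$ plays no role.
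\item[-] His constant depends on $n$ in an unspecified way. Ours is a fixed multiple of $(n-1)^2$, while $\lambda_0\leq(n-1)^2/4$ for every group.
\item[-] His method also applies to other residually finite groups, under a vanishing condition on Betti numbers of degree $n/2$. We ask instead for a bound on the dimension, and residual finiteness is not needed.
\end{itemize}
Inequalities in the opposite direction, bounding the critical exponent from below in terms of the homological dimension, are due to Kapovich \cite{Kap09}.

Our tools have several precedents. Theorem \ref{theo-coupling} combines the measurable chain homotopies of Gaboriau \cite{Gab02} with the F\o lner-type dimension count of Cheeger and Gromov \cite{CG86}. Couplings go back to Gromov \cite{Gro93}, and the use of invariant random maps in place of homomorphisms is due to Monod \cite{Mon06}. Theorem \ref{theo-folding} is a random, finite-dimensional analogue of the equivariant maps $\HH^m\to\HH^\infty$ of Monod and Py \cite{MP14}, which contract large distances by an arbitrary factor. Folding is the extreme case of bending along a hyperplane, for which see \cite{JM87}.

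\section{Preliminaries}

\subsection{Spherical means and critical exponent}
Let $X=\HH^n_\KK$, let $G=\Isom(X)$ and let $\Gamma<G$ be discrete and torsion-free. We set $M=\Gamma\backslash X$. The group $G$ is unimodular, and we normalize its Haar measure $dg$ so that $g\mapsto go$ sends it to the volume of $X$. The following formula is due to Elstrodt, Patterson, Sullivan and Corlette.

\begin{prop}[\cite{Sul87}, \cite{Cor90}]\label{prop-EPS}
We have $\lambda_0(M)=h_\Gamma(h_X-h_\Gamma)$ if $h_\Gamma\geq h_X/2$, and $\lambda_0(M)=h_X^2/4$ otherwise.
\end{prop}

In particular statements (i) and (ii) of Theorem \ref{theo-main} are equivalent.

We regard functions on $M$ as $\Gamma$-invariant functions on $X$. For $r\geq0$ let $A_r\psi(x)$ be the mean of $\psi$ on the sphere of $X$ of center $x$ and radius $r$. The operator $A_r$ is a self-adjoint contraction of $L^2(M)$. The stabilizer of $o$ is transitive on the spheres around $o$, so for real $\psi\in L^2(M)$ and $y\in X$ we have
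\begin{equation}\label{eq-coefficient}
\int_{\Gamma\backslash G}\psi(gy)\,\psi(go)\,dg=\langle A_{d(o,y)}\psi,\psi\rangle.
\end{equation}

\begin{lemma}\label{lemma-spherical}
Suppose $h_\Gamma\geq h_X/2$ and let $r$ be a bounded, non-negative random variable. Then $\Vert\EE A_r\Vert\geq\exp\big(-(h_X-h_\Gamma)\,\EE r\big)$.
\end{lemma}
\begin{proof}
We use the standard theory of spherical functions (\cite{Hel84}, Chapter IV). Let $\Delta$ be the non-negative Laplacian. For $\lambda\geq0$ let $\varphi_r(\lambda)$ be the value, at distance $r$ from $o$, of the radial $\lambda$-eigenfunction on $X$ which equals $1$ at $o$. It is continuous in $(r,\lambda)$ and bounded by $1$. On $L^2(M)$ we have $A_r=\varphi_r(\Delta)$, as one sees by decomposing $L^2(\Gamma\backslash G)$ into irreducible representations. Hence $\EE A_r$ is a continuous function of $\Delta$. Since $\lambda_0=\lambda_0(M)$ belongs to the spectrum, $\Vert\EE A_r\Vert\geq\EE\varphi_r(\lambda_0)$.

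Put $c=h_X-h_\Gamma$, so that $\lambda_0=c(h_X-c)$ by Proposition \ref{prop-EPS}. If $B$ is a Busemann function vanishing at $o$, then $e^{-cB}$ is a $\lambda_0$-eigenfunction, so $\varphi_r(\lambda_0)$ is its mean on the sphere of radius $r$. As $B$ is $1$-Lipschitz, $\varphi_r(\lambda_0)\geq e^{-cr}$. We conclude by Jensen's inequality.
\end{proof}

\subsection{Cohomological dimension and $\ell^2$-Betti numbers}
The inequality $\cd_\QQ\Gamma\leq k$ means that the trivial module $\QQ$ has a projective resolution of length $k$ over $\QQ\Gamma$. This property passes to subgroups, and free groups have it with $k=1$. If $\Gamma$ is countable and $k\geq1$, the resolution can be chosen countable and free: truncate a countable free resolution in degree $k$, then add a free module of countably infinite rank in degrees $k$ and $k-1$ (Eilenberg's trick, see \cite{Bro82}, Chapter VIII).

Let $\Pi$ be the fundamental group of a finite aspherical simplicial complex, with universal cover $K$. We fix a finite set $\Sigma_i$ of representatives for the orbits of $i$-simplices, and we orient the simplices equivariantly. Then $\Pi\Sigma_i$ is a basis of the space $C_i$ of rational $i$-chains, and an orthonormal basis of the real Hilbert space $\ell^2C_i$. The boundary operator $\partial$ is bounded. A chain $c\in\ell^2C_j$ is \emph{harmonic} if it lies in the kernel of
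$$\mathsf D=(\partial,\partial^*)\colon\ell^2C_j\to\ell^2C_{j-1}\oplus\ell^2C_{j+1}.$$
If $\mathsf h$ is the orthogonal projection onto $\ker\mathsf D$, then by definition
\begin{equation}\label{eq-betti}
b_j^{(2)}(\Pi)=\sum_{\sigma\in\Sigma_j}\langle\mathsf h\sigma,\sigma\rangle.
\end{equation}
Closed hyperbolic manifolds exist in every dimension \cite{Bor63}. The fundamental group of one of dimension $2j$ satisfies $b_j^{(2)}>0$ (\cite{Dod79}; see also \cite{Luc02}, Theorem 1.62).

\section{Spectral gap for couplings}
In this section we prove Theorem \ref{theo-coupling}. We fix $\Pi$, $\Gamma$ and $\Omega$ as in its statement, we keep the notation $K$, $C_i$, $\Sigma_i$, and we put $j=k+1$. Let $\Omega_\Gamma$ and $\Omega_\Pi$ be fundamental domains for the two actions. Identifying $Z=\Gamma\backslash\Omega$ with $\Omega_\Gamma$ gives a $\sigma$-finite measure $\mu$ on $Z$, which is preserved by $\Pi$.

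\subsection{A measurable contraction}
The next lemma is the only place where we use the dimension of $\Gamma$ and the existence of $\Omega_\Pi$. A family of linear maps between countable vector spaces is called measurable if its value on each vector is a measurable function of the parameter.

\begin{lemma}\label{lemma-contraction}
There is a measurable family of linear maps $J_z\colon C_i\to C_{i+1}$, for $z\in Z$ and $i\geq0$, such that $J_{zu}=u^{-1}J_zu$ for all $u\in\Pi$ and
$$\partial J_z+J_z\partial=\mathrm{id}\qquad\text{on }C_j.$$
\end{lemma}
\begin{proof}
Let $E_*$ be a countable free resolution of $\QQ$ over $\QQ\Gamma$ with $E_j=0$, and let $\mathcal E_i$ be a $\QQ\Gamma$-basis of $E_i$. We fix enumerations of all the sets $E_i$ and $C_i$. Both augmented complexes are exact. We build measurable families of augmentation-preserving chain maps $\alpha_\omega\colon C_*\to E_*$ and $\beta_\omega\colon E_*\to C_*$, for $\omega\in\Omega$, satisfying
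$$\alpha_{\gamma\omega u}=\gamma\,\alpha_\omega\,u,\qquad\beta_{\gamma\omega u}=u^{-1}\beta_\omega\,\gamma^{-1}\qquad(\gamma\in\Gamma,\ u\in\Pi).$$

We argue by induction on the degree $i$. In degree $-1$ both maps are the identity of $\QQ$. For $\omega_0\in\Omega_\Gamma$ and $\sigma\in\Sigma_i$, let $\alpha_{\omega_0}(\sigma)$ be the first element of $E_i$ whose boundary is the cycle $\alpha_{\omega_0}(\partial\sigma)$. In general we write $\omega u=\gamma\omega_0$ with $\omega_0\in\Omega_\Gamma$ and we put $\alpha_\omega(u\sigma)=\gamma\alpha_{\omega_0}(\sigma)$. The resulting family is measurable and equivariant, and it commutes with $\partial$ by equivariance.

In the same way, for $\omega_0\in\Omega_\Pi$ and $e\in\mathcal E_i$, let $\beta_{\omega_0}(e)$ be the first element of $C_i$ with boundary $\beta_{\omega_0}(\partial e)$. We put $\beta_\omega(\gamma e)=u^{-1}\beta_{\omega_0}(e)$ when $\omega=\gamma\omega_0u$.

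The chain map $\theta_\omega=\beta_\omega\alpha_\omega$ satisfies $\theta_{\gamma\omega u}=u^{-1}\theta_\omega u$. So it depends only on the class $z\in Z$ of $\omega$, and it vanishes on $C_j$ because $E_j=0$. Finally we define $J_z$ by induction, starting from $J_z=0$ in degree $-1$. For $\sigma\in\Sigma_i$ let $J_z(\sigma)$ be the first chain whose boundary is the cycle $\sigma-\theta_z\sigma-J_z\partial\sigma$, and put $J_z(u\sigma)=uJ_{zu}(\sigma)$. Then $\partial J_z+J_z\partial=\mathrm{id}-\theta_z$ in all degrees.
\end{proof}

The maps $J_z$ need not be bounded, and we have no control on them as $\Gamma$ varies. The dimension count below does not need any.

\subsection{Dimension of equivariant fields}
Consider Hilbert spaces of the form $\ell^2(\Pi\Sigma)$, where $\Sigma$ is a finite set of representatives of orbits of simplices. A \emph{field of operators} between two of them is a uniformly bounded, measurable family $T=(T_z)_{z\in Z}$ with $T_{zu}=u^{-1}T_zu$. The trace of a field of positive operators is
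$$\tr T=\sum_{\sigma\in\Sigma}\int_Z\langle T_z\sigma,\sigma\rangle\,d\mu(z)\in[0,+\infty].$$
Every field satisfies $\tr T^*T=\tr TT^*$. Indeed $\langle T_z\sigma,u\tau\rangle=\langle T_{zu}u^{-1}\sigma,\tau\rangle$, and it is enough to square, to integrate using the invariance of $\mu$, and to sum over $u$ and over the representatives $\sigma,\tau$.

A \emph{field of subspaces} $V=(V_z)$ is a family of closed subspaces whose orthogonal projections $p_V$ form a field of operators. We set $\dim V=\tr p_V$. Kernels and closures of images of fields of operators are fields of subspaces, by the measurable functional calculus. Applying $\tr T^*T=\tr TT^*$ to the partial isometries in the polar decomposition of $Tp_V$, we get
\begin{equation}\label{eq-rank}
\dim V=\dim(V\cap\ker T)+\dim\overline{TV}.
\end{equation}
A measurable family of subsets $S_z\subseteq\Pi\Sigma$ with $S_{zu}=u^{-1}S_z$ defines the field $\ell^2(S_z)$. Its dimension is
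$$\vert S\vert:=\sum_{\sigma\in\Sigma}\mu\{z:\sigma\in S_z\}.$$

\begin{lemma}\label{lemma-no-harmonic}
Let $S$ be such a family of sets of $j$-simplices, with $\vert S\vert<+\infty$. Then the field $U_z=\ell^2(S_z)\cap\ker\mathsf D$ has dimension $0$.
\end{lemma}
\begin{proof}
Given $R>0$, call a simplex $\tau$ \emph{tame at $z$} if the chain $J_z(\tau)$ is supported within combinatorial distance $R$ of $\tau$ and has coefficients of absolute value at most $R$. Let $S^R_z$ be the set of $\sigma\in S_z$ such that $\sigma$ and all its faces of dimension $j-1$ are tame at $z$. These families are equivariant and increase to $S$. Since $\vert S\vert<+\infty$, we have $\vert S\setminus S^R\vert\to0$ as $R\to+\infty$.

The complex $K$ is uniformly locally finite. So the matrix of $J_z$, restricted to the columns of the tame simplices, has bounded entries and a bounded number of non-zero entries in each row and column. It is therefore bounded on $\ell^2$. Hence the identity $c=\partial J_zc+J_z\partial c$ extends by continuity to all $c\in\ell^2(S_z^R)$. If such a $c$ is harmonic then
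$$\Vert c\Vert^2=\langle\partial J_zc,c\rangle=\langle J_zc,\partial^*c\rangle=0.$$
Thus the projection onto $\ell^2(S_z\setminus S_z^R)$ is injective on $U_z$. By \eqref{eq-rank} we get $\dim U\leq\vert S\setminus S^R\vert$ for every $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-coupling}]
Put $b=b_j^{(2)}(\Pi)$. Consider all the triples $(\tau,u\sigma,v\sigma')$ in which $\tau\in\Sigma_{j-1}\cup\Sigma_{j+1}$ and $u\sigma,v\sigma'$ are $j$-simplices incident to $\tau$, possibly equal, with $u,v\in\Pi$ and $\sigma,\sigma'\in\Sigma_j$. We let $s_1,\ldots,s_N$ be the list of the corresponding elements $u^{-1}v$. It depends only on $K$ and on the chosen representatives. It is symmetric under inversion, so $P$ is self-adjoint. Moreover $N\geq(j+1)\#\Sigma_j>b$. We set $\varepsilon=b/N$ and $\rho=\sqrt{1-\varepsilon^2}$.\vspace{1mm}

\noindent\textbf{Step 1.} \emph{Every $B\subseteq Z$ of finite measure satisfies $\langle P\one_B,\one_B\rangle\leq(1-\varepsilon)\mu(B)$.}\\
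Let $S_z=\{u\sigma:\sigma\in\Sigma_j,\ zu\in B\}$. This family is equivariant and $\vert S\vert=\#\Sigma_j\cdot\mu(B)<+\infty$. Let $\pi_z$ be the projection onto $\ell^2(S_z)$ and let $V_z=\overline{\pi_z(\ker\mathsf D)}$. The operator $\pi_z\mathsf h\pi_z$ is a positive contraction with image in $V_z$, so it is bounded above by the projection onto $V_z$. By \eqref{eq-betti},
$$\dim V\geq\tr(\pi\mathsf h\pi)=b\,\mu(B).$$

Call a simplex of dimension $j\pm1$ \emph{mixed at $z$} if it is incident both to a $j$-simplex in $S_z$ and to a $j$-simplex outside $S_z$. Let $c$ be harmonic and let $\tau$ be not mixed. The coefficient of $\tau$ in $\mathsf D\pi_zc$ is either an empty sum or the coefficient of $\tau$ in $\mathsf Dc$, so it is $0$. Hence $\mathsf DV_z$ is supported on the mixed simplices. If a representative $\tau$ is mixed at $z$, then $zu\in B$ and $zv\notin B$ for one of the triples above. By the invariance of $\mu$,
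$$\dim\overline{\mathsf DV}\leq\sum_{i=1}^N\mu\{z\in B:zs_i\notin B\}=N\big(\mu(B)-\langle P\one_B,\one_B\rangle\big).$$
Lemma \ref{lemma-no-harmonic} gives $\dim(V\cap\ker\mathsf D)=0$. So $\dim V=\dim\overline{\mathsf DV}$ by \eqref{eq-rank}, and the claim follows.\vspace{1mm}

\noindent\textbf{Step 2.} \emph{$\Vert P\Vert\leq\rho$.}\\
This is Cheeger's inequality. Since $P$ is self-adjoint and preserves positivity, it is enough to bound $\langle P\psi,\psi\rangle$ for $\psi\geq0$ of norm $1$. Let $B_t=\{\psi^2>t\}$. By Step 1,
$$I:=\frac1N\sum_{i=1}^N\int_Z\min\{\psi(z)^2,\psi(zs_i)^2\}\,d\mu=\int_0^{+\infty}\langle P\one_{B_t},\one_{B_t}\rangle\,dt\leq1-\varepsilon.$$
The same average with the maximum in place of the minimum equals $2-I$. The Cauchy-Schwarz inequality gives $\langle P\psi,\psi\rangle\leq\sqrt{I(2-I)}\leq\rho$.
\end{proof}

\section{Random foldings of the hyperbolic space}
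In this section we prove Theorem \ref{theo-folding}. We use the hyperboloid model of $\HH^n$, $n\geq 2$, with Lorentzian product $\langle\cdot,\cdot\rangle$.

\subsection{The folding process}
A hyperplane of $\HH^n$ has the form $H=e^\perp$, for a unit spacelike vector $e$ defined up to sign. The volume of the de Sitter space $\{\langle e,e\rangle=1\}$ induces an invariant measure $dH$ on the set of hyperplanes. The hyperplanes meeting a compact set have finite measure, and those through a given point have measure zero.

Let $\xi$ be a geodesic line. A hyperplane which crosses $\xi$ transversally at $\xi(s)$ has normal vector
$$e=\cos\vartheta\,\xi'(s)+\sin\vartheta\,w,\qquad\vartheta\in[0,\tfrac\pi2),$$
where $w$ is a unit vector orthogonal to $\xi(s)$ and $\xi'(s)$. In these coordinates the volume element is $\cos\vartheta\,\sin^{n-2}\vartheta\,ds\,d\vartheta\,dw$. Put $W=\sin^2\vartheta$. We can then normalize $dH$ so that, on these hyperplanes, $(s,W)$ is distributed as the product of the Lebesgue measure and of the probability law
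$$\mathbb P(W\leq t)=t^{(n-1)/2},\qquad0\leq t\leq1.$$
For $0\leq a<\frac{n-1}2$ this law satisfies
\begin{equation}\label{eq-moments}
\EE(1-W)=\frac2{n+1},\qquad\EE\,W^{-a}-1=\frac{2a}{n-1-2a}.
\end{equation}

If $o\notin H$, the \emph{fold} $f_H\colon\HH^n\to\HH^n$ is the identity on the side of $H$ which contains $o$, and the reflection in $H$ on the other side. It is $1$-Lipschitz and fixes $o$, so it maps each ball $\overline B(o,R)$ into itself. It is the identity on this ball if $H$ does not meet it.

\begin{defin}
Take a Poisson process of pairs $(\tau,H)$, with $\tau\geq0$, of intensity $d\tau\,dH$. The \emph{folding map at time $t$} is the composition $F_t\colon\HH^n\to\HH^n$ of the folds $f_H$ with $\tau\leq t$, applied in increasing order of $\tau$.
\end{defin}

Almost surely only finitely many of these hyperplanes meet $\overline B(o,R)$, and they have distinct times. So $F_t$ is well defined, is $1$-Lipschitz and fixes $o$. For $\mathbf x\in\overline B(o,R)^p$, the tuple $F_t(\mathbf x)$ is a Markov jump process in $\overline B(o,R)^p$ with bounded jump rate. Its generator is
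$$\mathcal L\Psi(\mathbf x)=\int\big(\Psi(f_H(\mathbf x))-\Psi(\mathbf x)\big)\,dH,$$
which is a bounded operator on the bounded Borel functions on $\overline B(o,R)^p$.

\begin{lemma}\label{lemma-invariance}
Let $\Psi\colon(\HH^n)^p\to[0,+\infty]$ be Borel and invariant under the diagonal action of $\Isom(\HH^n)$. Then $\mathbf x\mapsto\EE\,\Psi(F_t(\mathbf x))$ is invariant too.
\end{lemma}
\begin{proof}
By monotone convergence we may suppose that $\Psi$ is bounded. Then
$$\EE\,\Psi(F_t(\mathbf x))=\sum_{i\geq0}\frac{t^i}{i!}\,\mathcal L^i\Psi(\mathbf x),$$
so it is enough to show that $\mathcal L$ preserves the locally bounded invariant functions. The tuple $f_H(\mathbf x)$ is obtained by reflecting the points that lie on one side of $H$. Reflecting instead those on the other side gives a congruent tuple. So, for invariant $\Psi$, the number $\Psi(f_H(\mathbf x))$ does not depend on $o$, and it is unchanged when the same isometry is applied to $H$ and $\mathbf x$. As $dH$ is invariant, so is $\mathcal L\Psi$.
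\end{proof}

\subsection{The distance between two points}
Let $x=\xi(0)$ and $y=\xi(r)$. A fold changes their distance only if $H$ separates them, that is if $0<s<r$. In this case $\langle x,e\rangle=-\cos\vartheta\sinh s$ and $\langle y,e\rangle=\cos\vartheta\sinh(r-s)$. The new distance $r'$ is the distance from $x$ to $y-2\langle y,e\rangle e$, so
\begin{equation}\label{eq-jump}
\begin{aligned}
\cosh r'&=\cosh r-2\cos^2\vartheta\,\sinh s\,\sinh(r-s)\\
&=W\cosh r+(1-W)\cosh(r-2s).
\end{aligned}
\end{equation}
Therefore $r_t=d(F_t(x),F_t(y))$ is a Markov process with values in $[0,r_0]$. From $r$ it jumps at rate $r$ to the value $r'$ given by \eqref{eq-jump}, where $s$ is uniform in $[0,r]$ and independent of $W$. It is convenient to use the variable
$$Y=1+\log\cosh r,\qquad\text{which satisfies }r\leq Y\leq r+1.$$
We write $Y_t$ and $Y'$ for its values at $r_t$ and $r'$.

\begin{lemma}\label{lemma-two-points}
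The following estimates hold.
\begin{itemize}
\item[(i)] $\EE\,r_t\leq e^{-2t/(n+1)}\,r_0+2$ for every $t\geq0$.
\item[(ii)] If $a\colon[0,T]\to(0,\frac{n-1}2)$ solves $a'=\frac{2a}{n-1-2a}$, then $\EE\,e^{-a(T)Y_T}\leq e^{-a(0)r_0}$.
\end{itemize}
\end{lemma}
\begin{proof}
From \eqref{eq-jump} and $\log t\leq t-1$ we get
$$Y'-Y\leq-(1-W)\Big(1-\frac{\cosh(r-2s)}{\cosh r}\Big).$$
We integrate over $s\in[0,r]$ and $W$. By \eqref{eq-moments},
$$\mathcal LY\leq-\frac2{n+1}(r-\tanh r)\leq-\frac2{n+1}(Y-2).$$
Gr\"onwall's lemma gives $\EE Y_t-2\leq e^{-2t/(n+1)}(Y_0-2)$. This implies (i), since $r_t\leq Y_t$ and $Y_0-2\leq r_0$.

Equation \eqref{eq-jump} also gives $\cosh r'\geq W\cosh r$, that is $e^{-aY'}\leq W^{-a}e^{-aY}$. The jump rate is $r\leq Y$, so by \eqref{eq-moments}
$$\mathcal L\,e^{-aY}\leq\frac{2a}{n-1-2a}\,Ye^{-aY}.$$
Consequently
$$\frac d{dt}\,\EE\,e^{-a(t)Y_t}\leq\Big(\frac{2a(t)}{n-1-2a(t)}-a'(t)\Big)\,\EE\big(Y_te^{-a(t)Y_t}\big)=0.$$
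As $Y_0\geq r_0$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-folding}]
Put $q=\frac{n-1}{4m}$. If $q\leq1$ the inclusion $\HH^m\subseteq\HH^n$ has the required properties, so we suppose $q>1$. The solution of $a'=\frac{2a}{n-1-2a}$ with $a(0)=m$ is increasing, and it reaches the value $\frac{n-1}4$ at time
$$T=\int_m^{(n-1)/4}\frac{n-1-2a}{2a}\,da=\frac{n-1}2\log q-\frac{n-1}4+m.$$
We let $F$ be the restriction of $F_T$ to $\HH^m$.\vspace{1mm}

\noindent\textbf{Invariance.} Every isometry of $\HH^m$ extends to $\HH^n$, so (i) follows from Lemma \ref{lemma-invariance}.\vspace{1mm}

\noindent\textbf{Properness.} Let $\mathcal N$ be a maximal $1$-separated subset of $\HH^m$. The volume entropy of $\HH^m$ is $m-1$, so Lemma \ref{lemma-two-points}.(ii) gives
$$\EE\sum_{x\in\mathcal N}\exp\Big(-\frac{n-1}4\big(d(o,F(x))+1\big)\Big)\leq\sum_{x\in\mathcal N}e^{-m\,d(o,x)}<+\infty.$$
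Hence, almost surely, every ball of $\HH^n$ contains $F(x)$ for only finitely many $x\in\mathcal N$. Since $F$ is $1$-Lipschitz and $\mathcal N$ is $1$-dense, $F$ is proper.\vspace{1mm}

\noindent\textbf{Contraction.} Using $\log q\leq q/e$ and $m\geq2$ we find
$$\frac{2T}{n+1}\geq\log q-\frac{2\log q}{n+1}-\frac12\geq\log q-\frac1{2em}-\frac12\geq\log q-\frac35.$$
So $e^{-2T/(n+1)}\leq\frac2q=\frac{8m}{n-1}$, and (iii) follows from Lemma \ref{lemma-two-points}.(i).
\end{proof}

\section{The gap for the critical exponent}
We fix $k\geq1$ and we put $m=2k+2$. We choose once and for all a triangulated closed hyperbolic $m$-manifold $\Pi\backslash\HH^m$ and a point $o\in\HH^m$. Since $b^{(2)}_{k+1}(\Pi)>0$, Theorem \ref{theo-coupling} provides $s_1,\ldots,s_N$ and $\rho$. We set $R=\max_id(o,s_io)$. All these data depend only on $k$.

Let now $X$ and $\Gamma$ be as in Theorem \ref{theo-main}. We have totally geodesic inclusions $\HH^m\subseteq\HH^n\subseteq X$, where $\HH^n$ is the set of real points of $X$, and every isometry of $\HH^n$ extends to $X$. Let $F$ be the random map of Theorem \ref{theo-folding}.

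\subsection{The coupling}
Let $\Omega\subseteq X^\Pi$ be the Borel set of the maps $\omega\colon\Pi\to X$ for which the preimage of every ball is finite. The groups $\Gamma$ and $\Pi$ act on it by
$$(\gamma\omega u)(v)=\gamma\,\omega(uv).$$
Let $\nu$ be the image of the product of $dg$ and of the law of $F$ under the map
$$(g,F)\longmapsto\big(v\mapsto gF(vo)\big).$$
It is a measure on $\Omega$ by Theorem \ref{theo-folding}.(ii). The evaluation $\omega\mapsto\omega(1)$ sends $\nu$ to the volume of $X$, so $\nu$ is $\sigma$-finite.

\begin{prop}\label{prop-coupling}
The space $(\Omega,\nu)$ is a coupling of $\Gamma$ and $\Pi$. For real $\psi\in L^2(M)$, the function $\tilde\psi(\omega)=\psi(\omega(1))$ on $Z=\Gamma\backslash\Omega$ satisfies $\Vert\tilde\psi\Vert=\Vert\psi\Vert$ and, for every $u\in\Pi$,
\begin{equation}\label{eq-transfer}
\int_Z\tilde\psi(zu)\,\tilde\psi(z)\,d\mu(z)=\EE\,\langle A_{d(o,F(uo))}\psi,\psi\rangle.
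\end{equation}
\end{prop}
\begin{proof}
\textbf{Invariance of the measure.} The $\Gamma$-invariance comes from the left invariance of $dg$. Let $v_1,\ldots,v_p\in\Pi$ and let $\Phi\geq0$ be a Borel function on $X^p$. The function $\Psi(\mathbf x)=\int_G\Phi(g\mathbf x)\,dg$ is $G$-invariant, because $G$ is unimodular. So its restriction to $(\HH^n)^p$ is invariant under $\Isom(\HH^n)$. For $u\in\Pi$ we have
$$\int_\Omega\Phi\big(\omega(uv_1),\ldots,\omega(uv_p)\big)\,d\nu=\EE\,\Psi\big(F(uv_1o),\ldots,F(uv_po)\big),$$
which does not depend on $u$ by Theorem \ref{theo-folding}.(i). Thus $\nu$ and its image under $u$ agree on the cylinder sets. Among these there is a sequence of sets of finite measure that exhausts $\Omega$, so the two measures coincide.\vspace{1mm}

\noindent\textbf{Fundamental domains.} The group $\Gamma$ acts freely on $X$ with a Borel fundamental domain $X_\Gamma$, and we take $\Omega_\Gamma=\{\omega:\omega(1)\in X_\Gamma\}$. For $\omega\in\Omega$ let $\mathrm{Min}(\omega)\subseteq\Pi$ be the finite, non-empty set on which $d(o,\omega(\cdot))$ attains its minimum. We have $\mathrm{Min}(\omega u)=u^{-1}\mathrm{Min}(\omega)$. As $\Pi$ is torsion-free, it acts freely on the countable set of its finite non-empty subsets. We choose a representative in each orbit, and we let $\Omega_\Pi$ be the set of those $\omega$ for which $\mathrm{Min}(\omega)$ is a representative.\vspace{1mm}

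\noindent\textbf{The formula.} Since $F(o)=o$, the integral in \eqref{eq-transfer} equals
$$\EE\int_{\Gamma\backslash G}\psi(gF(uo))\,\psi(go)\,dg,$$
and we apply \eqref{eq-coefficient}. The equality of the norms is the case $u=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-main}]
We claim that one can take
$$\kappa_k=\min\Big\{\frac12,\ \frac{\log(1/\rho)}{48\,mR}\Big\}.$$
By Proposition \ref{prop-EPS} it is enough to prove (i), and we may suppose $h_\Gamma\geq h_X/2$. Fix an integer $\ell\geq1$. Let $u$ be a product of $\ell$ terms chosen uniformly from the list $s_1,\ldots,s_N$, independently of each other and of $F$. Consider the random variable $r=d(o,F(uo))$. Since $d(o,uo)\leq\ell R$, it is bounded, and Theorem \ref{theo-folding}.(iii) gives
$$\EE\,r\leq\frac{8m}{n-1}\,\ell R+2.$$
Averaging \eqref{eq-transfer} over $u$ and applying Theorem \ref{theo-coupling}, we obtain
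$$\big\vert\langle(\EE A_r)\psi,\psi\rangle\big\vert=\big\vert\langle P^\ell\tilde\psi,\tilde\psi\rangle\big\vert\leq\rho^\ell\,\Vert\psi\Vert^2$$
for every real $\psi\in L^2(M)$. The operator $\EE A_r$ is self-adjoint, so its norm is at most $\rho^\ell$. Comparing with Lemma \ref{lemma-spherical} we find
$$\ell\log\frac1\rho\leq(h_X-h_\Gamma)\Big(\frac{8m}{n-1}\,\ell R+2\Big).$$
We divide by $\ell$ and let $\ell\to+\infty$:
$$h_X-h_\Gamma\geq\frac{\log(1/\rho)}{8mR}\,(n-1).$$
Finally $h_X\leq4n+2\leq6(n-1)$, because $n\geq4$. Hence $h_X-h_\Gamma\geq\kappa_kh_X$.
\end{proof}

\subsection{Consequences}
By Selberg's lemma, statement (i) of Theorem \ref{theo-main} also holds for finitely generated groups with torsion, since passing to a subgroup of finite index does not change the critical exponent. For convex cocompact groups it becomes a statement on the limit set $\Lambda(\Gamma)$.

\begin{cor}\label{cor-limit-set}
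Let $\Gamma<\Isom(\HH^n)$ be non-elementary and convex cocompact, and let $p$ be the topological dimension of $\Lambda(\Gamma)$. If $n\geq2p+4$, then the Hausdorff dimension of $\Lambda(\Gamma)$ is at most $(1-\kappa_{p+1})(n-1)$.
\end{cor}
\begin{proof}
We may suppose that $\Gamma$ is torsion-free. It is a hyperbolic group with boundary $\Lambda(\Gamma)$, so its integral cohomological dimension is $p+1$ by \cite{BM91}. Thus $\cd_\QQ\Gamma\leq p+1$. The Hausdorff dimension of $\Lambda(\Gamma)$ equals $h_\Gamma$ by \cite{Sul79}.
\end{proof}

A normal Riemannian covering of a complete manifold, with amenable deck group, has the same $\lambda_0$ as its base. This theorem goes back to Brooks; see \cite{BMP18} for the general case. It enlarges the class of groups to which Theorem \ref{theo-main} applies.

\begin{cor}\label{cor-amenable}
The conclusions of Theorem \ref{theo-main} still hold if the assumption $\cd_\QQ\Gamma\leq k$ is replaced by the existence of a series $\Gamma=\Gamma_0\rhd\Gamma_1\rhd\cdots\rhd\Gamma_l$ with amenable quotients and $\cd_\QQ\Gamma_l\leq k$.

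In particular $h_\Gamma\leq(1-\kappa_1)h_X$ whenever $n\geq4$ and $\Gamma<\Isom(\HH^n_\KK)$ is a discrete group isomorphic to a subgroup of the fundamental group of a hyperbolic surface or of a finite-volume hyperbolic $3$-manifold.
\end{cor}
\begin{proof}
We have $\lambda_0(\Gamma\backslash X)=\lambda_0(\Gamma_l\backslash X)$, which proves the first statement. The fundamental group of a hyperbolic surface is free or has a free normal subgroup with quotient $\ZZ$. A finite-volume hyperbolic $3$-manifold has a finite normal cover which fibers over the circle (\cite{Ago13}, \cite{Wis21}). In both cases we get a series with amenable quotients that ends with a free group, and we intersect it with the given subgroup.
\end{proof}

\section{Examples}
We end by discussing the assumptions of Theorem \ref{theo-main} and the size of the gap.

\begin{ex}[Low dimensions]
A torsion-free, non-uniform lattice of $\HH^2$ is free and has exponent $1$. The fiber subgroup of the figure-eight knot group is free of rank two, and it is normal with quotient $\ZZ$ in a lattice of $\HH^3$. So its quotient manifold has $\lambda_0=0$, and its exponent is $2$. Hence the condition $n\geq2k+2$ is sharp for $k=1$. We do not know whether it is sharp for $k\geq2$.
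\end{ex}

\begin{ex}[Groups of large dimension]
A cocompact lattice of $\HH^{n-1}$ acts on $\HH^n$ as a convex cocompact group of infinite covolume and of exponent $n-2$. So a gap proportional to $n$ cannot hold without some restriction on the group.
\end{ex}

\begin{ex}[Schottky groups above one half]\label{ex-half}
Identify $\partial\HH^n$ with $\mathbb R^{n-1}\cup\{\infty\}$. Choose two disjoint closed balls in the open unit cube, and a M\"obius map $g$ sending the exterior of the first onto the interior of the second. By Klein's combination theorem, $g$ and the integer translations generate a discrete group $\Gamma_0\cong\ZZ^{n-1}*\ZZ$. It is non-elementary and contains a parabolic subgroup of divergence type with exponent $\frac{n-1}2$. So $h_{\Gamma_0}>\frac{n-1}2$ by \cite{DOP00}.

The conjugates of $g$ by the translations freely generate a normal subgroup $\Gamma_1$ with quotient $\ZZ^{n-1}$. Therefore $\lambda_0(\Gamma_1\backslash\HH^n)=\lambda_0(\Gamma_0\backslash\HH^n)<\frac{(n-1)^2}4$. Take a compactly supported function on $\Gamma_1\backslash\HH^n$ with Rayleigh quotient below $\frac{(n-1)^2}4$, and a compact connected submanifold containing its support. The fundamental group of this submanifold is finitely generated. So the submanifold lifts homeomorphically to $\Gamma\backslash\HH^n$, for a subgroup $\Gamma$ generated by finitely many of the conjugates of $g$. This $\Gamma$ is a classical Schottky group, and $h_\Gamma>\frac{n-1}2$ by Proposition \ref{prop-EPS}.
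\end{ex}

Let $\sigma_n$ be the supremum of the critical exponents of the discrete free groups of isometries of $\HH^n$. Theorem \ref{theo-main} and Example \ref{ex-half} give
$$\frac12<\frac{\sigma_n}{n-1}\leq1-\kappa_1\qquad\text{for all }n\geq4,$$
while this ratio equals $1$ for $n=2,3$. The value $\frac12$ also appears in \cite{CLWY26}, where it is proved that the lower half of the growth spectrum of a hyperbolic group has no gaps. We leave open the question whether $\sigma_n/(n-1)$ tends to $\frac12$.

\end{document}
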